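\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbf B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\p}{\mathbf p}
\newcommand{\bD}{\mathbf D}
\newcommand{\bE}{\mathbf E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bI}{\mathbf I}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\sD}{\mathsf D}
\newcommand{\sF}{\mathsf F}
\newcommand{\sH}{\mathsf H}
\newcommand{\sM}{\mathsf M}
\newcommand{\sS}{\mathsf S}
\newcommand{\eps}{\varepsilon}
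\newcommand{\err}{\mathrm{err}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}
\title{Rectifiability of branch points of stationary integral varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $V$ be a stationary integral $m$-varifold in an open subset of $\R^{m+n}$, of any codimension and multiplicity. We prove that the singular points at which $V$ approaches a plane at a power rate form a countably $(m-2)$-rectifiable set. We also prove that, outside a countably $(m-2)$-rectifiable set, every singular point is a junction point: along a sequence of scales, $V$ bends in one direction only. No minimizing, stability or $\eps$-regularity property is assumed.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A unique continuation theorem is often the first half of a structure theorem. A nonconstant harmonic function of $m$ variables has finite order at every point, and as a consequence its critical set is countably $(m-2)$-rectifiable. For minimal surfaces the critical points correspond to the \emph{branch points}, the singular points at which some tangent cone is a plane with multiplicity.

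For area minimizing currents both halves are known. Almgren \cite{Alm} used his frequency function to exclude infinite order of contact between the sheets, and deduced that the singular set has dimension at most $m-2$; see also \cite{DS}. Its rectifiability was proved by De Lellis, Minter and Skorobogatova \cite{DSk,DMS} and by Krummel and Wickramasekera \cite{KW}. Brena and Decio \cite{BD} excluded infinite order of contact with a smooth minimal surface, and asked whether stationarity could replace minimality.

Much less is known for stationary integral varifolds; see \cite{BDD}. Naber and Valtorta \cite{NV2} proved that the strata defined by tangent cones are rectifiable, but these strata do not distinguish branch points from regular points. Two recent preprints of OpenAI \cite{O1,O2} show that the singular set is $\mathcal H^m$-null and has dimension at most $m-1$. Bounds of codimension two have required more structure. Krummel and Wickramasekera \cite{KW2} proved rectifiability of the branch set for two-valued $C^{1,\alpha}$ graphs. Krummel, Minter and Wickramasekera \cite{KMW} bounded its dimension by $m-2$ in classes with an $\eps$-regularity property, which makes the varifold a Lipschitz multigraph near a plane. Small catenoids show that this property fails in general.

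Throughout, $V$ is a stationary integral $m$-varifold in an open set $U\subseteq\R^{m+n}$, with $m\ge2$. Its singular set $\Sing V$ consists of the points of $\spt V$ near which $V$ is not an integer multiple of a smooth embedded minimal surface. A set is countably $d$-rectifiable if countably many Lipschitz images of $\R^d$ cover it up to an $\mathcal H^d$-null set.

\begin{thm}[Branch points]\label{main1}
Let $\cB$ be the set of $x\in\Sing V$ such that, for some $\alpha=\alpha(x)>0$,
\begin{equation}\label{power}
\liminf_{r\searrow0}\ \frac1{r^{m+2+\alpha}}\min_{\pi}\int_{\B_r(x)}\dist^2(X-x,\pi)\,d\|V\|(X)=0,
\end{equation}
where $\pi$ ranges over $m$-planes. Then $\cB$ is countably $(m-2)$-rectifiable. In particular it is countable if $m=2$.
\end{thm}

The branch points treated in \cite{KW2,KMW} all satisfy \eqref{power}. To describe the other singular points, let $\Lambda_1(x,r)\le\dots\le\Lambda_{m+n}(x,r)$ be the eigenvalues of the quadratic form
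\begin{equation}\label{tilt}
v\longmapsto r^{-m}\int_{\B_r(x)}|v^\perp|^2\,d\|V\|,
\end{equation}
where $v^\perp$ is the component of $v$ normal to $V$. Thus $\Lambda_m$ is comparable to the optimal tilt excess, and is positive at singular points. We call $x\in\Sing V$ a \emph{junction point} if $\liminf_{r\searrow0}\Lambda_{m-1}/\Lambda_m=0$. If $x$ has no flat tangent cone, this says that some tangent cone is a union of half-planes with a common boundary. The definition also allows the angles of the junction to tend to zero.

\begin{thm}[Stratification]\label{main2}
For $0\le d\le m-1$ the set
\[
\mathcal S^d=\Big\{x\in\Sing V\setminus\cB:\ \liminf_{r\searrow0}\frac{\Lambda_{d+1}(x,r)}{\Lambda_m(x,r)}>0\Big\}
\]
is countably $d$-rectifiable. Consequently, the singular points which are not junction points form a countably $(m-2)$-rectifiable set.
\end{thm}

Since $\Sing V=\cB\cup\mathcal S^{m-1}$, the two theorems extend the rectifiable stratification of \cite{NV2} to every singular point. The dimensions cannot be lowered.

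\begin{ex}
Near the origin of $\R^3\times\R^{m-2}$, take the sum of $\{x_3=0\}$ and of Scherk's graph $\{x_3=\log(\cos x_2/\cos x_1)\}$. Then $\cB=\{0\}\times\R^{m-2}$. The other singular points, where $|x_1|=|x_2|\neq0$, form an $(m-1)$-dimensional set of junction points.
\end{ex}

\subsection{Short outline of the proof}
We use two deep results as black boxes: the signed excess estimate of the preprint \cite{O1} (Theorem \ref{signed}) and the Reifenberg theorems of \cite{NV1} (Appendix \ref{app}). The task is to show that, at each point, the failure of $V$ to be homogeneous is square summable over scales. The passage from such a pinching estimate to rectifiability follows the scheme of \cite{NV1,DMSV}.

At points of $\cB$ we measure heights from exact minimal surfaces, as in \cite{BDF,O1}, and use a frequency whose numerator is the excess of mass, as in \cite{O1,O2}. We never glue these surfaces into a center manifold, and never compare the frequencies of two of them. Instead, each surface is compared with the \emph{thickness} of $V$, which does not depend on any surface, over a long range of scales $[R^{1+\delta},R]$. This shows that the thickness has a finite order of vanishing, and it bounds the pinching by a telescoping series.

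At the other points we use a variant of the planar frequency of \cite{KW}. There its almost monotonicity is proved under a decay hypothesis, which is exactly what fails outside $\cB$. We show that the error is controlled by the derivative of $1/|\log W|$, where $W$ is the drop of density. It is therefore integrable however slowly $V$ converges.

\subsection{Future directions}
Two natural problems are not settled here.

\smallskip\noindent\textbf{Question 1.} Is the whole branch set countably $(m-2)$-rectifiable? We leave out the branch points which are junction points and at which the decay is slower than every power. For those we obtain only $(m-1)$-rectifiability.

\smallskip\noindent\textbf{Question 2.} Does $\cB$ have locally finite $\mathcal H^{m-2}$ measure?

\section{Notation, height and thickness}

Open balls of $\R^{m+n}$ are denoted by $\B_r(x)$, and $V_{x,r}$ is the image of $V$ under $X\mapsto(X-x)/r$. We write $v=v^\top+v^\perp$ for the decomposition along the tangent plane of $V$. Integrals without a specified measure are taken with respect to $\|V\|$. A dot denotes $r\,d/dr$. We use freely the monotonicity formula, the mean value inequality, and the compactness and constancy theorems \cite{All,Sim}.

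We put $\pi_0=\R^m\times\{0\}$ and write $X=(X',X'')\in\R^m\times\R^n$.

\begin{defn}[Thickness]
The thickness of $V$ in $\B_r(z)$ is
\[
\tau(z,r)=\sup\big\{|X_1''-X_2''|-|X_1'-X_2'|:\ X_1,X_2\in\spt V\cap\B_r(z)\big\}.
\]
\end{defn}

It is nondecreasing and left continuous in $r$. The \emph{height} of $V$ over a set is the largest distance of a point of $\spt V\cap\B_r(z)$ from that set. The thickness is at most three times the height over any $1$-Lipschitz graph.

\section{Proof of the main results}

In both proofs we verify the hypothesis of Lemma \ref{crit}.

\subsection{Proof of Theorem \ref{main1}}
By Proposition \ref{dich}, every $x\in\cB$ has integer density and approaches its tangent plane at a power rate. We split $\cB$ into countably many pieces and consider one piece $Z$. After a rotation, Assumption \ref{fast} holds on $Z$ with a fixed $Q$. Proposition \ref{degree} gives a finite degree at each point. Splitting again, we may assume that one rational $\theta$ satisfies \eqref{theta} on all of $Z$. This fixes $\delta$ and the radii $R_k$ of Definition \ref{model}.

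Apply Proposition \ref{degree} with an exponent slightly larger than $\theta$, and then Proposition \ref{center} in $\B_{4R_k}(x)$. After a last splitting, which makes all thresholds uniform, we obtain $k_0$ with the following property. For $k\ge k_0$ and $x\in Z$ there is a surface $\cM_{x,k}$ which is a $k$-model at every point of $Z\cap\B_{2R_k}(x)$.

Let $Z_k$ be a maximal $R_k$-separated subset of $Z$. For large $j$ define $k=k(j)$ by $R_{k+4}<2^{-j}\le R_{k+3}$ and, with the notation \eqref{defpinch}, set
\[
p_j(z)=2^{-\delta j}+\sum_{x\in Z_k\cap\B_{2R_k}(z)}\mathcal P(\cM_{x,k},z,2^{-j}).
\]
The sum has a bounded number of terms, so $\sum_jp_j(z)<\infty$ by Proposition \ref{pinch}. Given $x\in Z$, choose $\bar x\in Z_k\cap\B_{R_k}(x)$. The surface $\cM_{\bar x,k}$ appears in $p_j(z)$ for every $z\in Z\cap\B_{2^{-j}}(x)$. Hence Proposition \ref{spine1} gives the hypothesis of Lemma \ref{crit} with $d=m-2$.\qed

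\subsection{Proof of Theorem \ref{main2}}
For $z\in\mathcal S^d$ let $p_j(z)=p(z,2^{-j})$, as in \eqref{defp}. This sequence is summable by Proposition \ref{dich}. Proposition \ref{spine2} and Lemma \ref{crit} show that $\mathcal S^d$ is countably $d$-rectifiable. Finally, a singular point which is not a junction point lies in $\cB\cup\mathcal S^{m-2}$.\qed

\part{Centered minimal surfaces}

In this Part we compare $V$ with a nearby minimal surface. We then correct the surface so that the height of $V$ over it is controlled by the thickness. The proofs are in Section \ref{proofs1}.

\section{Assumptions and parameters}

Fix an integer $Q\ge1$. Constants $C$ depend only on $m,n,Q$ unless we say otherwise. The integer $J\ge6$ comes from Theorem \ref{signed}, the constant $\eta=\eta(m,n,Q)>0$ is small, and
\[
\gamma=\frac1{4m},\qquad\beta=\frac{\gamma}{10m}.
\]

\begin{defn}\label{adm}
Let $z\in\spt V$ and $\B_{4R}(z)\subseteq U$. Suppose that the mass ratios of $V$ at $z$, at radii up to $4R$, are within $\eta$ of $Q$. Let $0\le\lambda\le\eta$. A minimal surface $\cM$ is \emph{$(\lambda,h)$-admissible} in $\B_R(z)$ if the following hold.
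\begin{itemize}
\item In this ball $\cM$ is connected, has no boundary, and is the graph of a map $g$ over a domain of $\pi_0$.
\item $|Dg|\le\eta$ and $|D^jg|\le(\lambda/R)^{j-1}$ for $2\le j\le J$.
\item The height of $V$ over $\cM$ in $\B_R(z)$ is at most $hR$.
\end{itemize}
It is \emph{centered} if moreover, after scaling to $R=1$,
\begin{equation}\label{centered}
\int_{\B_{\rho-\sqrt h}(z)}\dist^2(\cdot,\cM)\le C_0\rho^m\tau(z,\rho)^2+h^{9/4}\qquad\text{for all }\rho\le1 .
\end{equation}
Here $C_0$ is the constant produced by Proposition \ref{center}.
\end{defn}

Both properties persist when $h$ is increased. We always take $h$ smaller than a constant and put $L=\log(1/h)$. The letter $K$ denotes a factor of the form $L^C$.

Let $\p$ be the nearest point projection on $\cM$, and let $y=X-\p(X)$. Functions and fields on $\cM$ are extended by composition with $\p$. Let $T$ be the projection on $T_{\p(X)}\cM$ and $A_y$ the shape operator in the direction $y$, so that $D\p=(I-A_y)^{-1}T$. On $T_{\p(X)}\cM$ define
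\[
S(v,v)=|v^\perp|^2,\qquad e=\operatorname{tr}S.
\]
Then $|v^\perp|\le\sqrt e\,|v|$ for $v$ tangent to $\cM$, and $|\nu^\top|\le\sqrt e\,|\nu|$ for $\nu$ normal to $\cM$. We consider the measures on $\cM$
\[
\sM=\p_\#\|V\|-Q\mathcal H^m,\qquad \sS=\p_\#(S\|V\|),\qquad\sD=\operatorname{tr}\sS,\qquad\sH=\p_\#(|y|^2\|V\|),
\]
and $\sF=\sD+\lambda^2\sH$. \textbf{In the rest of this Part, $\cM$ is $(\lambda,h)$-admissible in $\B_1=\B_1(0)$.}

\section{First variations, signed excess and centering}

Below, $\nabla$ and $\dv$ are taken on $\cM$, and $\mathcal L$ is the Jacobi operator of $\cM$.

\begin{lem}[First variations]\label{var}
We have $\dv_Vy=e+O(\lambda|y|e+\lambda^2|y|^2)$. Let $f$ be a function, $Y$ a tangent field and $\phi$ a normal field, all supported in $\cM\cap\B_{1-2h}$. Let $\mathcal E$ be the integral of $e+|y|^2$ over their supports. Then
\begin{align}
\int fe&=\int y\cdot(\nabla f)^\perp+O\Big(\lambda^2\!\int|f||y|^2+h\mathcal E\|f\|_{C^1}\Big),\label{outer}\\
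\int|y|^2\dv Y&=2\int y\cdot Y^\perp+O\big(h\mathcal E\|Y\|_{C^1}\big),\label{ibp}\\
\int\dv Y\,d\sM&=\int S:\nabla Y+O\Big(\lambda^2\!\int|Y|(|y|^2+|y|\sqrt e)+h\mathcal E\|Y\|_{C^1}\Big),\label{inner}\\
\int y\cdot\mathcal L\phi&=O\big(\mathcal E\|\phi\|_{C^2}\big).\label{jacobi}
\end{align}
\end{lem}

As in \cite{BDF}, the first assertion gives the Caccioppoli and mean value inequalities: for $\B_{2s}(X)\subseteq\B_{1-2h}$,
\begin{equation}\label{cacc}
s^{2-m}\int_{\B_s(X)}e+\sup_{\spt V\cap\B_s(X)}|y|^2\le Cs^{-m}\int_{\B_{2s}(X)}|y|^2 .
\end{equation}

The next statement is \cite[Lemma 2.5 and Theorem 3.1]{O1}, restated in \cite[Section 3]{O2}. We specialize it to minimal reference surfaces, take $1/\lambda$ as the unit of length used there, and weaken the error term. The case $\lambda=0$ is the flat case of those results.

\begin{thm}[Signed excess]\label{signed}
Let $B\subseteq\cM$ be a geodesic ball of radius $l$ with $10B\subseteq\B_{1-2h}$. Suppose that $\p_\#\|V\|(10B)\le Cl^m$, and that a fixed smooth average of $\p_\#\|V\|$ on $B$ is within $1/4$ of $Q$. If $l^{-m}\sF(10B)\le\epsilon$ and $\epsilon$ is small enough, then
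\[
|\sM|(5B)\le C\,\sF(10B).
\]
If in addition $\lambda(l+h)\le\epsilon^{1/(7m)}$, then
\[
\int f\,d(2\sM-\sD-C\lambda^2\sH)\le Cl^m\epsilon|\log\epsilon|^{-4}
\]
for every $f$ supported in $B$ with $0\le f\le1$ and $\operatorname{Lip}f\le C/l$.
\end{thm}

\begin{prop}\label{global}
Let $0\le f\le1$ be supported in $\cM\cap\B_{1-1/(20L)}$, with $\operatorname{Lip}f\le h^{-2\beta}$. Then
\begin{gather*}
\int f\,d|\sM|\le C\int f\,d\sF+h^{2+3\gamma/2},\\
2\int f\,d\sM\le(1+L^{-3})\int f\,d\sD+C\lambda^2\int f\,d\sH+h^{2+3\gamma/2}.
\end{gather*}
\end{prop}

\begin{prop}[Centering]\label{center}
Suppose that $\lambda$ and the slope of $\cM$ are at most $\eta/2$. There is a minimal surface $\cM'$ which is $(\lambda+h^{1/J},Kh)$-admissible and centered in every ball $\B_R(z)\subseteq\B_{1-1/L}$ that has $R\ge1/4$ and satisfies the mass condition of Definition \ref{adm}. Its slope exceeds that of $\cM$ by at most $\sqrt h$.
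\end{prop}

\section{Proofs of the results of Part 1}\label{proofs1}

\begin{proof}[Proof of Lemma \ref{var}]
Split $\R^{m+n}$ into the tangent and normal spaces of $\cM$ at $\p(X)$. The projection on the tangent plane of $V$ has tangential block $I-S$ and mixed blocks $O(\sqrt e)$. Since $\operatorname{tr}A_y=0$,
\[
\dv_Vy=m-\operatorname{tr}\big((I-S)(I-A_y)^{-1}\big)=e+O(\lambda|y|e+\lambda^2|y|^2).
\]
Testing stationarity with $fy$ and with $|y|^2Y$ gives \eqref{outer} and \eqref{ibp}.

For \eqref{inner} we test with $(I-A_y)Y$, as in \cite[Lemma 2.2]{O1}. The tangential block of its differential is
\[
\big((I-A_y)\nabla Y-(\nabla A)_yY\big)(I-A_y)^{-1}.
\]
By the Codazzi equation and minimality, its trace is $\dv Y+O(\lambda^3|y|^2|Y|)$. The symmetrized mixed block is $O(\lambda^2|y||Y|)$ and the normal block vanishes. Since $\int_\cM\dv Y\,d\mathcal H^m=0$, we get \eqref{inner}.

For \eqref{jacobi} we test with $\phi-\sum_i(y\cdot\nabla_{e_i}\phi)e_i$, where $(e_i)$ is an orthonormal tangent frame. The tangential block is $-(A_\phi+y\cdot\nabla^2\phi)(I-A_y)^{-1}$, whose trace is $-y\cdot\mathcal L\phi+O(|y|^2\|\phi\|_{C^2})$. The symmetrized mixed block is $O(|y|\|\phi\|_{C^1})$ and the normal block vanishes.
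\end{proof}

\begin{proof}[Proof of Proposition \ref{global}]
Let $l=h^{2\gamma}$. Cover $\spt f$ by geodesic balls $B_i$ of radius $l$ and centers $q_i$, such that the $10B_i$ have bounded overlap. Take a subordinate partition of unity $\chi_i$ with $\operatorname{Lip}\chi_i\le C/l$.

Since $h\ll l$, at scale $l$ the varifold is close to an integer multiple of a plane near every point of $\cM\cap\B_{1-1/(40L)}$. By connectedness the integer is the same everywhere, and it is $Q$ at the origin. By \eqref{cacc} we have $\sum_i\sF(10B_i)\le Kh^2$. Hence
\[
\epsilon_i=l^{-m}\sF(10B_i)+h^3\in[h^3,h],
\]
and Theorem \ref{signed} applies in every $B_i$.

Multiply its two conclusions, the second with the test function $\chi_i$, by $f(q_i)$, and sum over $i$. Replacing $f(q_i)$ by $f$ in each integral costs in total at most $Klh^{2-2\beta}$. The terms $h^3$ contribute at most $Ch^3$. Both are $o(h^{2+3\gamma/2})$.
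\end{proof}

\begin{proof}[Proof of Proposition \ref{center}]
\textbf{Step 1: the surface.} Put $\Omega_j=\cM\cap\B_{1-j/(10L)}$. Let $\Gamma$ be the inverse of $\mathcal L$ on $\Omega_1$ with zero boundary values, which exists since $\lambda$ is small. Let $\chi$ be a cutoff supported in $\Omega_2$ and equal to $1$ on $\Omega_3$. Define a distribution $u$ on $\Omega_3$ by
\[
Q\langle u,\phi\rangle=\int y\cdot\big(\phi-\mathcal L(\chi\Gamma\phi)\big).
\]
By \eqref{jacobi}, \eqref{cacc} and the Schauder estimates,
\[
\Big|\int y\cdot\phi-Q\langle u,\phi\rangle\Big|\le Kh^2\|\phi\|_{C^{1/2}}.
\]
If $\phi=\mathcal L\phi_1$ with $\phi_1\in C^\infty_c(\Omega_3)$, then $\chi\Gamma\phi=\phi_1$ and $\langle u,\phi\rangle=0$. So $u$ is a Jacobi field, and interior estimates give $\|u\|_{C^3(\Omega_4)}\le Kh$.

By the implicit function theorem there is a normal field $u'$ on $\Omega_5$, with $\|u'-u\|_{C^{2,1/2}}\le Kh^2$, whose graph $\cM'$ is minimal. Interior estimates show that $\cM'$ is $Kh$-close to $\cM$ in $C^J$ over $\Omega_6$. This gives admissibility and the bound on the slope.

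Put $\tilde y=y-u'$, so that $\dist(\cdot,\cM')\le|\tilde y|\le Kh$. By Proposition \ref{global}, $|\sM|(\Omega_6)\le Kh^2$. Therefore
\begin{equation}\label{mean}
\Big|\int\tilde y\cdot\phi\Big|\le Kh^2\|\phi\|_{C^{1/2}}
\end{equation}
for every Lipschitz normal field $\phi$ supported in $\Omega_6$.

\textbf{Step 2: comparison with the thickness.} Let $\B_\rho(z)\subseteq\B_{1-1/L}$ and $\tau=\tau(z,\rho)$. The normal spaces of $\cM$ are almost vertical. So any two points of $\spt V\cap\B_\rho(z)$ satisfy
\[
|\tilde y(X_1)-\tilde y(X_2)|\le C|\p(X_1)-\p(X_2)|+C\tau .
\]
For each coordinate consider the function $q\mapsto\inf_X(\tilde y_i(X)+C|q-\p(X)|)$, the infimum being over these points. Truncate it at $\pm Kh$ and project the resulting vector on the normal bundle. We obtain a normal field $\nu$ with $\operatorname{Lip}\nu\le C$, $|\nu|\le Kh$, and $|\tilde y-\nu|\le C\tau$ on $\spt V\cap\B_\rho(z)$.

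Let $\zeta$ be a cutoff on $\cM$ between the radii $\rho-\frac23\sqrt h$ and $\rho-\frac13\sqrt h$ about $z$. Then $\operatorname{Lip}(\zeta\nu)\le C$, so $\|\zeta\nu\|_{C^{1/2}}\le K\sqrt h$. By \eqref{mean},
\[
\int\zeta|\tilde y|^2\le\int\zeta|\tilde y-\nu|^2+2\int\tilde y\cdot\zeta\nu\le C\rho^m\tau^2+Kh^{5/2}.
\]
This implies \eqref{centered} in all the balls of the statement.
\end{proof}

\part{Frequency functions}

Section \ref{curved} treats the points of $\cB$ and Section \ref{planar} the others. The proofs are in Section \ref{proofs2}.

\section{Frequency over a minimal surface}\label{curved}

Let $\cM$ be admissible in a ball centered at $z$. On $\cM$ put
\[
\varrho=|\cdot-\p(z)|,\quad \mu=|\nabla\varrho|^2,\quad\xi=\frac{\varrho\nabla\varrho}{\mu},\quad w_r=\Big(1-\frac{\varrho^2}{r^2}\Big)_+^3,\quad\psi_r=6\Big(1-\frac{\varrho^2}{r^2}\Big)_+^2 .
\]
The factor $\mu$ is the one used by Garofalo and Lin \cite{GL}.

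\begin{defn}[Frequency and pinching]
We set
\[
\bH(r)=r^{-m}\int\psi_r\mu|y|^2,\qquad\bM(r)=2r^{2-m}\int w_r\,d\sM,\qquad\bP_a(r)=r^{-m}\int\psi_r\mu|\xi^\perp+ay|^2 .
\]
If $z$ is singular, then $\bH>0$. In that case the \emph{frequency} is $\bI=\bM/\bH$, and
\begin{equation}\label{defpinch}
\mathcal P(\cM,z,r)=\int_{4r}^{8r}\min_{a\in\R}\frac{\bP_a(s)}{\bH(s)}\,\frac{ds}s .
\end{equation}
\end{defn}

\begin{prop}[Frequency estimates]\label{freq}
Let $\cM$ be $(\lambda,h)$-admissible in $\B_1(z)$ and put $\err=h^{2+\gamma}$. Let $1\le a\le L^2$ and $h^\beta\le r\le1-1/L$. Then
\begin{equation}\label{weiss}
\dot\bM-a\dot\bH-2a(\bM-a\bH)\ge\bP_a-C(a^2L^{-3}+a\lambda^2r^2)\bH-Ca\,\err .
\end{equation}
If $\cM$ is centered, then
\begin{equation}\label{compare}
K^{-1}\sup_{\spt V\cap\B_{e^{-1/L}r}(z)}|y|^2\le\bH(r)\le C\tau(z,e^{1/L}r)^2+\err .
\end{equation}
Moreover, let $3h^\beta\le r\le r_0\le1-1/L$ with $a\log(r_0/r)\le L$, and put $\eps=C(\lambda^2r_0^2+1/L)$.
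\begin{itemize}
\item[(i)] If $\dot\bH\le2a\bH$ at $r_0$, then $\bM\le(1+\eps)a\bH+C\err$ at $r_0$.
\item[(ii)] If $\bM\le a\bH+C\err$ at $r_0$, then $\bM\le(1+\eps)a\bH+C\err$ at $r$, and
\[
\bH(r)\ge\frac1{CL}\Big(\frac r{r_0}\Big)^{2(1+\eps)a}\bH(r_0)-C\err .
\]
\end{itemize}
\end{prop}

In a ball of radius $R$ the same estimates hold after scaling, with $\err=R^2h^{2+\gamma}$.

\begin{ass}\label{fast}
The point $x$ is singular and has density $Q$. There are $\alpha>0$ and a plane through $x$, of slope at most $\eta/4$ over $\pi_0$, over which the height of $V$ in $\B_r(x)$ is $O(r^{1+\alpha})$.
\end{ass}

This assumption holds for the rest of the section, and constants may now depend on $x$. The next result is the unique continuation principle on which Theorem \ref{main1} rests. The number $\kappa$ is an analogue of the singularity degree of \cite{DSk}.

\begin{prop}[Finite degree]\label{degree}
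The limit
\[
\kappa=\lim_{r\searrow0}\frac{\log\tau(x,r)}{\log r}
\]
exists and lies in $(1,\infty)$. For every $\theta\in(0,\kappa-1)$ and all small $R$, there is an $(\eta/2,R^\theta)$-admissible surface in $\B_R(x)$ with slope at most $\eta/2$.
\end{prop}

\begin{defn}[Models]\label{model}
Fix $\theta$ with
\begin{equation}\label{theta}
\theta<\kappa-1<(1+\gamma/8)\theta .
\end{equation}
Let $\delta=\delta(\theta,m,n,Q)>0$ be small and put $R_k=\exp(-(1+\delta)^k)$. A \emph{$k$-model} at a point $z$ is a surface which is $(\eta,R_k^\theta)$-admissible and centered in $\B_{R_k}(z)$.
\end{defn}

\begin{prop}[Summable pinching]\label{pinch}
There is a summable sequence $(\varsigma_k)$ such that, for large $k$, every $k$-model at $x$ satisfies
\[
\int_{R_{k+5}}^{R_{k+2}}\frac{\bP_{\bI(r)}(r)}{\bH(r)}\,\frac{dr}r\le\varsigma_k .
\]
Moreover $\bI\to\kappa$ and $\err/\bH\to0$ as $k\to\infty$, uniformly on this interval and over all $k$-models.
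\end{prop}

\begin{prop}[Spine estimate]\label{spine1}
Let $k$ be large, let $\cM$ be a $k$-model at $x$, and let $R_{k+4}\le r\le R_{k+3}$. There is an $(m-2)$-dimensional subspace $\Pi$ such that
\[
\dist^2(z-x,\Pi)\le Cr^2\big(\mathcal P(\cM,x,r)+\mathcal P(\cM,z,r)+r^\delta\big)
\]
for every $z\in\Sing V\cap\B_r(x)$ at which $\cM$ is a $k$-model.
\end{prop}

\section{Planar frequency}\label{planar}

Let $x\in\Sing V$ have density $\Theta$. Put $w=(1-|X|^2)_+^3$ and $\psi=6(1-|X|^2)_+^2$. Integrating with respect to $\|V_{x,r}\|$, we set
\[
W=2\int w-2\Theta\int_{\pi_0}w\,d\mathcal H^m,\qquad G=\int\psi|X^\perp|^2,\qquad H=\min_\pi\int\psi\dist^2(X,\pi).
\]
Then $H>0$, $\dot W=2G$ and $W(0+)=0$. Let $y$ be the component of $X$ orthogonal to a minimizing plane, and put
\[
\omega=|\log W|^{-2},\qquad N=\Big(\frac WH-2\omega\Big)_+,\qquad P=\int\psi|X^\perp+Ny|^2,
\]
with $\omega=0$ if $W=0$. Finally let
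\begin{equation}\label{defp}
p(x,r)=\int_{4r}^{8r}\Big(\frac PH+G\Big)\frac{ds}s .
\end{equation}

\begin{prop}[Dichotomy]\label{dich}
If $x\in\cB$, then $\Theta$ is an integer, and there are $\alpha>0$ and a plane through $x$ over which the height of $V$ in $\B_r(x)$ is $O(r^{1+\alpha})$. If $x\notin\cB$, then
\[
\frac WH\to0,\qquad\frac{H(sr)}{H(r)}\to1\ \text{ for all }s>0,\qquad\int_0\Big(\frac PH+G\Big)\frac{dr}r<\infty .
\]
\end{prop}

\begin{prop}[Planar spine estimate]\label{spine2}
Let $x\in\mathcal S^d$. There is $C=C(x)$ such that, for every small $r$, some $d$-dimensional subspace $\Pi$ satisfies
\[
\dist^2(z-x,\Pi)\le Cr^2\big(p(x,r)+p(z,r)\big)\qquad\text{for all }z\in\Sing V\cap\B_r(x).
\]
\end{prop}

\section{Proofs of the results of Part 2}\label{proofs2}

\subsection{Proofs of the results of Section \ref{curved}}

\begin{proof}[Proof of Proposition \ref{freq}]
Estimate \eqref{compare} follows from \eqref{cacc} and \eqref{centered}. For the rest, introduce
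\[
\bD=r^{2-m}\int w_re,\qquad\bE=-r^{-m}\int\psi_r\mu\,y\cdot\xi^\perp,\qquad\bG=r^{-m}\int\psi_r\mu|\xi^\perp|^2 .
\]
Then $\bP_a=\bG-2a\bE+a^2\bH$, and by the Cauchy--Schwarz inequality
\begin{equation}\label{cs}
|\bE-a\bH|\le\sqrt{\bH\bP_a}.
\end{equation}

Put $\vartheta=\lambda^2r^2$. On $\{\varrho<r\}$ we have $\mu=1+O(\vartheta)$ and $\nabla\xi=I+O(\vartheta)$. We also have
\[
\dv(\mu\xi)=m,\qquad\nabla w_r=-r^{-2}\psi_r\mu\xi,\qquad\dot w_r=-\xi\cdot\nabla w_r,\qquad\dot\psi_r=-\xi\cdot\nabla\psi_r .
\]
Use \eqref{ibp} with $Y=\psi_r\mu\xi$, \eqref{inner} with $Y=w_r\xi$, and \eqref{outer} and Proposition \ref{global} with $f=w_r$. Since $\mathcal E\le Kh^2$ and $r\ge h^\beta$, we get
\begin{gather}
\dot\bH=2\bE+O(\vartheta\bH+\err),\qquad\bD=\bE+O(\vartheta\bH+\err),\label{id1}\\
\dot\bM=2\bM-2\bD+2\bG+O(\vartheta\bD+\vartheta\bH+\err),\notag\\
-C(\bD+\bH+\err)\le\bM\le(1+L^{-3})\bD+C\vartheta\bH+\err .\label{id2}
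\end{gather}
Hence the left side of \eqref{weiss} equals
\[
2\bP_a+2(a-1)(\bD-\bM)+O(\vartheta\bD+a\vartheta\bH+a\,\err).
\]
By \eqref{id2} this is at least $2\bP_a-C(aL^{-3}+\vartheta)\bD-Ca(\vartheta\bH+\err)$. Bounding $\bD$ by \eqref{id1} and \eqref{cs}, and using Young's inequality, we obtain \eqref{weiss}. Item (i) follows from \eqref{id1} and \eqref{id2}.

For (ii), on $[e^{-1/a}r,r_0]$ put
\[
\tilde a(s)=a\Big(1+\frac1L+C_1aL^{-3}\log\frac{r_0}s+C_1\lambda^2(r_0^2-s^2)\Big)\le(1+\eps)a\le2a .
\]
If $C_1$ and $C_2$ are large, \eqref{weiss} shows that $F=\tilde a\bH-\bM+C_2\err$ satisfies $\dot F\le2\tilde aF$. Since $F(r_0)\ge a\bH(r_0)/L$,
\[
F(s)\ge\frac aL\Big(\frac s{r_0}\Big)^{2(1+\eps)a}\bH(r_0).
\]
In particular $F\ge0$, which is the first claim. By \eqref{id1} and \eqref{id2} we also have $F\le C(\dot\bH+C_3a\bH+\err)$. Multiply by $(s/r)^{C_3a}$ and integrate against $ds/s$ over $[e^{-1/a}r,r]$. This gives the second claim.
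\end{proof}

\begin{proof}[Proof of Proposition \ref{degree}]
Write $\tau(r)=\tau(x,r)$. After decreasing $\alpha\le1$, both $\tau(r)$ and the height over the plane of Assumption \ref{fast} are at most $r^{1+\alpha}$ for $r\le r_0$. In this proof $\delta>0$ is any number that is small compared with $\alpha\beta$. We then take $r_0$ small, and allow constants to depend on $\delta$. Put
\begin{gather*}
L_k=(1+\delta)^k(1+\alpha)\log(1/r_0),\qquad\sigma_k=L_k^{-3/4},\\
\rho_k=\max\{r\le r_0:\tau(r)\le e^{-L_k}\},\qquad r_{k+1}=e^{-\sigma_k}\min\{r_k,\rho_{k+1}\}.
\end{gather*}
Since $\sum\sigma_k$ is small,
\begin{equation}\label{radii}
\rho_k\ge r_k\ge\tfrac12\rho_k\ge\tfrac12e^{-L_k/(1+\alpha)} .
\end{equation}

\textbf{Step 1: a sequence of surfaces.} We construct surfaces $\cM_k$ which are admissible in $\B_{r_k}(x)$, with parameter $\lambda_k$ and height at most $L_k^{C_4}e^{-L_k}$. Here $C_4=C_4(m,n,Q)$. We take for $\cM_0$ the given plane.

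Suppose that $\cM_k$ is given and let $r_{k+1}\le R\le r_k$. In $\B_R(x)$ we may take $h=L_k^{C_4}e^{-L_k}/R$. By \eqref{radii}, $\alpha L_k/4\le L\le L_k$. Proposition \ref{center} produces a centered surface, and by the choice of $\delta$ its error term satisfies
\begin{equation}\label{errk}
\err\le R^2(Kh)^{2+\gamma}\le e^{-2L_{k+3}} .
\end{equation}
Let $\cM_{k+1}$ be this surface for $R=\min\{r_k,\rho_{k+1}\}$. Since $\tau(R)\le e^{-L_{k+1}}$, estimate \eqref{compare} gives the required height. Also
\begin{equation}\label{lambdak}
\lambda_{k+1}\le\lambda_kR/r_k+e^{-\alpha L_k/(4J)} .
\end{equation}
So the $\lambda_k$, and the total change of slope, are as small as we wish if $r_0$ is small.

If $\inf r_k>0$, a subsequence of the $\cM_k$ converges to a minimal graph containing $\spt V$ near $x$. Then $x$ is regular by the constancy theorem, which is excluded. Thus $r_k\to0$. Since $\sum L_k^{-1/2}<\infty$, the number $s_k=\log(r_k/\rho_{k+1})$ is at least $L_k^{-1/2}$ for some $k$.

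\textbf{Step 2: a three circles inequality.} Put $b_k=\min\{s_k/L_k,\delta\}$ and $\eps_k=\lambda_k+L_k^{-1/4}$. We claim that
\begin{equation}\label{three}
s_k\ge L_k^{-1/2}\quad\Longrightarrow\quad b_{k+1}\ge(1-C\eps_k)b_k .
\end{equation}
Let $s=b_kL_k$, $\sigma=\sigma_k$ and $R=e^s\rho_{k+1}\le r_k$. Note that $\sigma\le\eps_ks$. We use the centered surface of Step 1 for this $R$, and regard $\bH$ as a function of $t=\log(r/R)$. Proposition \ref{freq} applies for $-3s\le t\le-\sigma$. By admissibility and \eqref{compare},
\[
\bH(-\sigma)\le Ke^{-2L_k},\qquad\bH(-s+2\sigma)\ge K^{-1}e^{-2L_{k+1}} .
\]

Take $a=(1+5\eps_k)\delta L_k/s\in[1,L^2]$. The function $e^{-2at}\bH$ is larger at $-s+2\sigma$ than at $-\sigma$, and its value at $-s+2\sigma$ is at least $e^{-2L_k}$. Let $t_0$ be a maximum point on the interval between them. Then $\dot\bH\le2a\bH$ and $\bH\ge e^{2at_0-2L_k}$ at $t_0$. Items (i) and (ii) of Proposition \ref{freq}, with \eqref{errk}, give
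\[
\bH(t)\ge K^{-1}\exp\big(2(1+C\eps_k)at-2L_k\big)-Ce^{-2L_{k+3}}\qquad(-3s\le t\le t_0).
\]

Now $L_{k+2}-L_k=(2+\delta)\delta L_k$. So at $t=-(2+\delta)(1-C'\eps_k)s$, with $C'$ large, the right side exceeds $L_ke^{-2L_{k+2}}$. By \eqref{compare} we get $\rho_{k+2}\le Re^{t+\sigma}$. Since $r_{k+1}=Re^{-s-\sigma}$, it follows that $s_{k+1}\ge(1+\delta)(1-C\eps_k)s$. This proves \eqref{three}.

\textbf{Step 3: conclusion.} We may assume that $C\eps_k\le\delta/4$. Once the hypothesis of \eqref{three} holds, it persists and $b_kL_k$ grows geometrically. Then \eqref{lambdak} gives $\sum\eps_k<\infty$, so $b_k$ converges to some $b\in(0,\delta]$.

Summing the $s_k$ gives $\log(1/r_k)\ge(b/\delta+o(1))L_k$. Hence $b\le\delta/(1+\alpha)$ by \eqref{radii}. Therefore $s_k/L_k=b_k$ for large $k$, and $\log(1/\rho_k)=(b/\delta+o(1))L_k$.

For $\rho_{k+1}<r\le\rho_k$ we have $L_k\le\log(1/\tau(r))<L_{k+1}$. So the upper and lower limits of $\log\tau(r)/\log r$ are finite, and their ratio is at most $(1+\delta)^2$. As $\delta$ is arbitrary, $\kappa$ exists. Clearly $\kappa\ge1+\alpha$.

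Finally, if $r_{k+1}\le R\le r_k$, then $e^{-L_{k+1}}<\tau(3R)$. So the height over $\cM_k$ is at most $R^{\kappa/(1+\delta)+o(1)}$. Taking $\delta$ small in terms of $\theta$ proves the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pinch}]
Here $h=R_k^\theta$ and $L=\theta(1+\delta)^k$. For small $\delta$, Proposition \ref{freq} applies on $[R_{k+7},R_k/2]$. By \eqref{compare}, \eqref{theta} and Proposition \ref{degree}, on this interval
\[
\log\bH=(2\kappa+o(1))\log r,\qquad\err\le h^{\gamma/2}\bH .
\]
Thus $\dot\bH\le2(\kappa+1)\bH$ somewhere in $[2R_{k+1},R_k/2]$. Items (i) and (ii) give $\bI\le C$ on $[R_{k+7},2R_{k+1}]$. Applying (ii) again, $\bH(2r)\le CL\bH(r)$ when $r$ and $2r$ lie in that interval. Together with \eqref{compare}, this yields
\begin{equation}\label{logs}
|\log\bH(r)-2\log\tau(x,r)|\le C\log L\qquad\text{on }[R_{k+6},R_{k+1}].
\end{equation}

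Let $a_j$ be the mean slope of $\log\tau(x,r)$, as a function of $\log r$, over $[R_{j+1},R_j]$. These numbers do not depend on the model, and $a_j\to\kappa$. Put $\eps_k=L^{-1/2}$, a summable sequence. By \eqref{logs}, the mean slope of $\frac12\log\bH$ on the same interval is $a_j+O(\eps_k)$ for $k+1\le j\le k+5$. For $r_0\le R_{k+1}$ the number $\eps$ of Proposition \ref{freq} is also $O(\eps_k)$.

Starting from a suitable radius in $[R_{k+2},R_{k+1}]$, items (i) and (ii) give
\[
\bI\le a_{k+1}+C\eps_k\qquad\text{on }[R_{k+5},R_{k+2}].
\]
Now fix $r$ in this interval and let $a=\max\{\bI(r),1\}$. Apply (ii) from $r$ to $R_{k+5}$, and then from $R_{k+5}$ to $R_{k+6}$. We find $a_{k+5}\le a+C\eps_k$. Since $\kappa>1$, for large $k$ this means
\[
\bI(r)\ge a_{k+5}-C\eps_k>1 .
\]
We may therefore take $a=\bI(r)$ in \eqref{weiss}, which becomes $\dot\bI\ge\bP_\bI/\bH-CL^{-3}$. Integrating, we obtain the claim with $\varsigma_k=a_{k+1}-a_{k+5}+C\eps_k$. For large $C$ and $k$ these numbers are nonnegative, and their series converges by telescoping.
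\end{proof}

Both spine estimates use the following lemma. As in \cite{HS,O2}, we pass to limits of measures and do not need convergence of any parametrization.

\begin{lem}\label{blow}
Let $V_i,\cM_i$ be such that, in each fixed ball $\B_R(0)$, the surface $\cM_i$ is $(o(1),o(1))$-admissible for $V_i$. Suppose that $\cM_i$ converges to a plane. Suppose also that, for some $\kappa\ge1$ and $\epsilon_i\to0$,
\[
\epsilon_i^{-2}\sH_i\rightharpoonup\sH\ne0,\qquad\int_{\B_R}|\xi^\perp+\kappa y|^2=o(\epsilon_i^2)\quad\text{for all }R .
\]
Along a subsequence, $\epsilon_i^{-2}(\sS_i,\sD_i,\sM_i)$ converges to some $(\sS,\sD,\sM)$, and the following hold.
\begin{itemize}
\item[(a)] $\sH$ is homogeneous of degree $2\kappa$ as a distribution, $\Delta\sH=2\sD$, and $\nabla\sM=\dv\sS$.
\item[(b)] Let $(v_i,b_i)\to(v,b)$, with $v$ in the limit plane and $\int_{\B_1}|(Tv_i)^\perp+b_iy|^2=o(\epsilon_i^2)$. Then $b=0$, and $\partial_v\sH=0$ and $\sS(v,v)=0$ in $\B_1$.
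\end{itemize}
\end{lem}

\begin{proof}
Compactness follows from \eqref{cacc} and the first part of Theorem \ref{signed}. Identity \eqref{ibp} with $Y=f\xi$ gives $X\cdot\nabla\sH=2\kappa\sH$. Identity \eqref{outer}, together with \eqref{ibp} for $Y=\nabla f$, gives $\Delta\sH=2\sD$. The last equation in (a) is the limit of \eqref{inner}.

In (b), identity \eqref{ibp} with $Y=fTv_i$ gives $\partial_v\sH=2b\sH$ in $\B_1$. The two sides have different degrees of homogeneity, so both vanish. Hence $b=0$, and then $\sS(v,v)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spine1}]
Rescale $\B_r(x)$ to $\B_1(0)$. In these units put $\epsilon^2=\bH(1)$, with center $x$. On any fixed ball, the rescaled curvature of $\cM$ and the rescaled height are $O(r^\delta)$. Let $\pi$ be the tangent plane of $\cM$ at $\p(x)$, and define on $\pi\times\R$
\[
\cQ(v,b)=\epsilon^{-2}\int_{\B_1}|(Tv)^\perp+by|^2 .
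\]

\textbf{Step 1: the $(m-1)$-th smallest eigenvalue of $\cQ$ is bounded below.} Consider any sequence with $k\to\infty$. By Proposition \ref{pinch}, \eqref{cs} and \eqref{id1}, both $\dot\bH/(2\bH)$ and $\bD/\bH$ tend to $\kappa$ in $L^2_{\rm loc}(0,\infty)$. Hence $\bH(s)/\epsilon^2\to s^{2\kappa}$, and Lemma \ref{blow} applies along a subsequence. Since $\bM/\bH\to\kappa$ as well, the limit measures satisfy
\begin{equation}\label{dm}
\int w_s\,d(\sD-\sM)=\tfrac\kappa2\,s^{m+2\kappa-2}\qquad\text{for all }s>0 .
\end{equation}

Suppose that $m-1$ eigenvalues tend to zero. By (b), in suitable coordinates on $\B_1$, the measure $\sH$ depends only on $X_1$ and $\sS=e_1\otimes e_1\,\sD$. By (a), $\sD$ also depends only on $X_1$, and $\nabla\sM=e_1\partial_1\sD=\nabla\sD$. So $\sD-\sM$ is a constant multiple of Lebesgue measure in $\B_1$. This contradicts \eqref{dm}, because $\kappa>1$.

\textbf{Step 2: the estimate.} Step 1 also shows that $\int_{\B_{10}}(|y|^2+e)\le C\epsilon^2$ for large $k$. Let $\xi_x,\xi_z$ be the radial fields of the two centers. By \eqref{defpinch} there is $a_z\in\R$ with
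\[
\int_{\B_1}|\xi_z^\perp+a_zy|^2\le C\epsilon^2\,\mathcal P(\cM,z,r),
\]
and likewise for $x$. Let $v$ be the projection of $(z-x)/r$ on $\pi$, which differs from $(z-x)/r$ by $O(r^\delta)$. The field $\xi_x-\xi_z-Tv$ is tangent to $\cM$ and is $O(r^\delta)$. Subtracting the two estimates gives
\[
\cQ(v,a_x-a_z)\le C\big(\mathcal P(\cM,x,r)+\mathcal P(\cM,z,r)+r^\delta\big).
\]
By Step 1, the right side bounds, up to a constant, the squared distance of $(v,a_x-a_z)$ from the span of the first $m-2$ eigenvectors of $\cQ$. Choose $\Pi$ to contain the projection of this span on $\pi$.
\end{proof}

\subsection{Proofs of the results of Section \ref{planar}}

\begin{proof}[Proof of Proposition \ref{dich}]
Integrals are taken with respect to $\|V_{x,r}\|$, and constants may depend on $x$.

\textbf{Step 1: basic estimates.} Stationarity gives $r\frac d{dr}\int f=-\int\nabla f\cdot X^\perp$ for $f\in C^1_c(\R^{m+n})$. Put $E=-\int\psi\,y\cdot X^\perp$, so that $E^2\le GH$. Let $h$ be the supremum of $|y|$ on $\spt V_{x,r}\cap\B_2$. For almost every $r$,
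\begin{equation}\label{Hdot}
0\le\dot H-2E\le C\min\{h^2,1\}\,G(2r).
\end{equation}
For a fixed plane $\pi$, the same computation shows that $H_\pi=\int\psi\dist^2(X,\pi)$ satisfies $\dot H_\pi\le H_\pi+CG(2r)$. By Gronwall's lemma and the mean value inequality,
\begin{equation}\label{hs}
\sup_{\spt V_{x,r}\cap\B_s}\dist^2(\cdot,\pi)\le C(s)\big(H_\pi(r)+W(8sr)\big)\qquad(s\ge1).
\end{equation}
In particular $h^2\le C(H(r)+W(16r))$.

If $h$ and $r$ are small enough, then $\Theta$ is an integer $Q$, and we claim that
\begin{equation}\label{virial}
W\le E+Ch^2|\log h|^{-3}.
\end{equation}
Take the minimizing plane as $\cM$. Testing stationarity with $wy$ gives $\int we=H+E$. Also $w(X)=w(\p(X))-\frac12\psi|y|^2+O(|y|^4)$. Hence
\[
W=2\int w\,d\sM-H+O(h^4),\qquad\int w\,d\sD=H+E+O(h^4).
\]
Now \eqref{virial} follows from Proposition \ref{global} in $\B_2$, with $\lambda=0$.

\textbf{Step 2: suppose that $\liminf W(16r)/H(r)>0$.} Then $h^2\le CW(16r)\to0$. By \eqref{virial},
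\[
W(r)\le\sqrt{GH}+o(1)W(16r)\le CG(r)+\tfrac14W(16r).
\]
Averaging over $[r,2r]$ gives $W(r)\le C(W(32r)-W(r))+\frac14W(32r)$. So $W$, and with it $h$, decays like a power of $r$. Minimizing planes at comparable scales differ by at most $Ch$, so they converge at the same rate. Thus $x\in\cB$ and the first conclusion of the proposition holds.

\textbf{Step 3: a monotonicity formula.} We claim that, for almost every small $r$ with $W(16r)\le H(r)$,
\begin{equation}\label{mono}
\dot{\mathcal N}\ge\frac{2P}H,\qquad\text{where }\ \mathcal N=N+\frac6{|\log W|}+CW(2r).
\end{equation}
Note that the derivative of $1/|\log W|$ is $\omega\dot W/W$. On the set $\{N=0\}$ we have, almost everywhere, $\dot N=0$ and $2P/H=\dot W/H\le2\omega\dot W/W$. So \eqref{mono} holds there, trivially so if $W=0$.

Suppose that $N>0$. Then $h^2\le CH\le CW|\log W|^2$, so \eqref{virial} gives
\[
\frac EH\ge\frac WH-\omega\ge\max\Big\{N,\frac W{2H}\Big\}.
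\]
Consequently $E/H\le2E^2/(HW)\le\dot W/W$. Since $P=G-2NE+N^2H$,
\[
\frac GH-\frac{WE}{H^2}=\frac PH+N\Big(\frac EH-N\Big)-2\omega\frac EH\ge\frac PH-2\omega\frac{\dot W}W .
\]
Using \eqref{Hdot} and $\dot\omega\le\omega\dot W/W$, we conclude that
\[
\dot N\ge\frac{2P}H-6\omega\frac{\dot W}W-CG(2r).
\]
This proves \eqref{mono}.

\textbf{Step 4: suppose that $\liminf W(16r)/H(r)=0$.} Given a small $\eps>0$, choose a small $r_0$ with $W(16r_0)\le\eps H(r_0)$ and $\mathcal N(r_0)\le2\eps$. Let $(r_1,r_0]$ be the maximal interval on which $W(16r)\le H(r)$. There \eqref{mono} gives
\[
W/H\le2\eps,\qquad\int_{r_1}^{r_0}\frac PH\,\frac{dr}r\le\eps .
\]
By \eqref{Hdot} we also have $|\dot H|/H\le2N+2\sqrt{P/H}+CG(2r)$. So $\log H$ varies by at most $C\sqrt\eps$ between $r$ and $\min\{16r,r_0\}$. Hence
\[
W(16r)\le2\eps H(\min\{16r,r_0\})\le4\eps H(r),
\]
and therefore $r_1=0$. Since $\eps$ is arbitrary, the three conclusions of the second alternative follow. They imply that $H(r)/r^\alpha\to\infty$ for every $\alpha>0$, so $x\notin\cB$.
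\end{proof}

\begin{proof}[Proof of Proposition \ref{spine2}]
Rescale $\B_r(x)$ to $\B_1(0)$, and write $\|\cdot\|$ for the norm of $L^2(\B_1,\|V_{x,r}\|)$. Put
\[
\epsilon^2=H(x,r),\qquad\bar z=(z-x)/r,\qquad\bar p=p(x,r)+p(z,r).
\]
Choose $s\in[4r,8r]$ at which $P/H+G\le C\bar p$ for both centers. Since $\bar z^\perp=X^\perp-(X-\bar z)^\perp$,
\begin{equation}\label{rough}
\|\bar z^\perp\|^2\le C\bar p .
\end{equation}

Fix $\epsilon_0>0$ and suppose first that $\epsilon\ge\epsilon_0$. A tangent cone with $\Lambda_m=0$ is a plane, so $\Lambda_m\ge c(\epsilon_0)$ for small $r$. As $x\in\mathcal S^d$, the same holds for $\Lambda_{d+1}$. Then \eqref{rough} proves the claim, with $\Pi$ spanned by the first $d$ eigenvectors of \eqref{tilt}. So we may assume that $\epsilon$ is as small as we wish.

Take as $\cM$ the plane $\pi$ spanned by the first $m$ eigenvectors of \eqref{tilt}, and let $y$ now refer to this plane. It minimizes the tilt in $\B_1$, so by \eqref{cacc} it is within $C\epsilon$ of the plane which minimizes $H$. By \eqref{hs} and Proposition \ref{dich}, $|y|\le C(R)\epsilon$ in each fixed ball $\B_R$ when $r$ is small. For $v\in\pi$, $b\in\R$ and affine maps $\ell:\pi\to\pi^\perp$, define
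\[
\cQ(v,b,\ell)=\epsilon^{-2}\|v^\perp+by+\epsilon\,\ell\circ\p\|^2 .
\]

\textbf{Step 1: the $(d+1)$-th smallest eigenvalue of $\cQ$ is bounded below when $r$ and $\epsilon$ are small.} Consider a sequence with $r,\epsilon\to0$. We have $\xi^\perp+y=X^\perp+y^\top$, which is $o(\epsilon)$ in $L^2_{\rm loc}$ by Proposition \ref{dich}. Also $\int\psi|y|^2\ge\epsilon^2$. So Lemma \ref{blow} applies along a subsequence, with $\kappa=1$.

Let $u$ be a weak limit of $\epsilon^{-1}\p_\#(y\|V\|)$. Testing stationarity with the fields $y_jY$ gives
\[
\int y\dv Y=\int Y^\perp+o(\epsilon).
\]
Hence $u$ is homogeneous of degree one, and $\epsilon^{-1}\p_\#(v^\perp\|V\|)\rightharpoonup-\partial_vu$. By \eqref{jacobi}, $u$ is harmonic, so it is linear. The plane $\pi$ is spanned by eigenvectors of \eqref{tilt}, so $\int_{\B_1}v^\perp$ has no component in $\pi^\perp$ when $v\in\pi$. Therefore $u=0$.

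Suppose that $\cQ\to0$ on $d+1$ orthonormal vectors $(v,b,\ell)$. Taking weak limits and using $u=0$, we get $\ell\to0$. Then Lemma \ref{blow}(b) gives $b\to0$ and $\|v^\perp\|=o(\epsilon)$. So $\Lambda_{d+1}=o(\epsilon^2)$, and $\Lambda_m=o(\epsilon^2)$ because $x\in\mathcal S^d$. It follows that $\sD=0$ in $\B_1$. Thus $\sH$ is nonnegative, harmonic in $\B_1$ and homogeneous of degree two. This forces $\sH=0$, a contradiction.

\textbf{Step 2: the estimate.} Let $N_z$, $H_z$ and $\pi_z$ be the frequency, the height and the minimizing plane at $(z,s)$. Let $y_z$ be the component of $X-\bar z$ orthogonal to $\pi_z$. Use the same notation for $x$.

The bound $|y|\le C\epsilon$ gives $H_z\le C\epsilon^2$ and $|\pi_z-\pi|\le C\epsilon$. Conversely $\epsilon^2\le CH_z$, by the mean value inequality for $|y_z|^2$. Hence
\[
y_z=y+\ell_z\circ\p+O(\epsilon^2)
\]
for an affine map $\ell_z:\pi\to\pi^\perp$. Moreover
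\[
\|(X-\bar z)^\perp+N_zy_z\|^2\le C\epsilon^2\bar p,\qquad N_z^2\epsilon^2\le CN_z^2H_z\le C(P+G)(z,s)\le C\bar p .
\]
The same estimates hold for $x$.

Write $\bar z=v+\nu$ with $v\in\pi$ and $\nu\in\pi^\perp$. Since $\Lambda_{m+1}\ge c$, estimate \eqref{rough} gives $|\nu|^2\le C\bar p$. Then $\|\nu^\perp-\nu\|^2\le|\nu|^2\int_{\B_1}e\le C\epsilon^2\bar p$. Subtracting the estimates for $x$ and $z$, we obtain
\[
\cQ\big(v,\ N_x-N_z,\ \epsilon^{-1}(\nu+N_x\ell_x-N_z\ell_z)\big)\le C\bar p .
\]
Let $\Pi$ contain the projection on $\pi$ of the first $d$ eigenvectors of $\cQ$. By Step 1, $\dist^2(v,\Pi)\le C\bar p$. Together with $|\nu|^2\le C\bar p$, this proves the claim.
\end{proof}

\appendix
\section{A rectifiability criterion}\label{app}

For a measure $\nu$ let
\[
\beta_\nu(x,t)^2=t^{-d-2}\inf_\Pi\int_{\B_t(x)}\dist^2(\cdot,\Pi)\,d\nu,
\]
where $\Pi$ ranges over affine $d$-planes. We use \cite[Theorems 3.3 and 3.4]{NV1} in the following form. Let $\nu$ be either the restriction of $\mathcal H^d$ to a closed set $Z$, or $\rho^d\sum_i\delta_{x_i}$ with disjoint balls $\B_\rho(x_i)$ and $\rho\le r$. There are dimensional constants $\delta_0,D_0$ such that, if
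\begin{equation}\label{carleson}
\int_{\B_s(x)}\int_0^s\beta_\nu(z,t)^2\,\frac{dt}t\,d\nu(z)\le\delta_0s^d\qquad\text{for all }\B_s(x)\subseteq\B_{2r}(x_0),
\end{equation}
then $\nu(\B_r(x_0))\le D_0r^d$. In the first case, $Z\cap\B_r(x_0)$ is moreover countably $d$-rectifiable.

\begin{lem}\label{crit}
Let $Z\subseteq\R^{m+n}$, and let $p_j:Z\to[0,\infty)$ satisfy $\sum_jp_j<\infty$ pointwise. Suppose that for each $x\in Z$ there is $C(x)$ such that, for all large $j$, some $d$-dimensional subspace $\Pi_j(x)$ satisfies
\[
\dist^2(z-x,\Pi_j(x))\le C(x)4^{-j}\big(p_j(x)+p_j(z)\big)\qquad\text{for all }z\in Z\cap\B_{2^{-j}}(x).
\]
Then $Z$ is countably $d$-rectifiable.
\end{lem}

\begin{proof}
Fix a small $\eps>0$. Split $Z$ into countably many pieces, multiply the $p_j$ by a constant on each piece, and rescale. We may then assume that $\operatorname{diam}Z<2^{-10}$, that the inequality holds for all $j\ge0$ with $C(x)=1$, and that $\sum_{j\ge0}p_j\le\eps$. If $d=0$, this forces $Z$ to have at most one point. So let $d\ge1$.

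The set of triples $(x,(p_j(x))_j,(\Pi_j(x))_j)$ has compact closure in the product topology, and the inequalities persist on this closure. Choosing a Borel section over $\overline Z$, we may assume that $Z$ is compact and that the $p_j$ are Borel.

Let $\nu$ be a measure on $Z$ with $\nu(\B_t(x))\le Dt^d$ at the scales involved. For $x\in Z$ and $2^{-j-1}<t\le2^{-j}$,
\[
\beta_\nu(x,t)^2\le C2^{jd}\int_{\B_{2^{-j}}(x)}\big(p_j(x)+p_j(z)\big)\,d\nu(z).
\]
By Fubini's theorem, the left side of \eqref{carleson} is at most $CD^2\eps s^d$.

Apply this first to $\nu=\rho^d\sum\delta_{x_i}$, where $\{x_i\}$ is a maximal $2\rho$-separated subset of $Z$. Scales below $2\rho$ do not contribute to \eqref{carleson}. The bound $\nu(\B_t(x))\le D_0t^d$ holds for $\rho\le t\le2\rho$, after enlarging $D_0$. If it holds for $\rho\le t\le r$, then by covering it holds with the constant $CD_0$ up to $32r$. For small $\eps$, \eqref{carleson} then gives it with the constant $D_0$ up to $2r$. By induction, $\nu(Z)\le C$, and the bound holds at all scales $t\ge\rho$.

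Letting $\rho\to0$ gives $\mathcal H^d(Z\cap\B_t(x))\le Ct^d$. So \eqref{carleson} also holds for the restriction of $\mathcal H^d$ to $Z$, and $Z$ is countably $d$-rectifiable.
\end{proof}

\end{document}
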